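\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathbb X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\Xw}{\Xi_p^w}
\newcommand{\mods}[1]{\,(\mathrm{mod}\,#1)}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

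\begin{document}

\title[$p$-adic $L$-functions and Hecke fields]{Algebraic independence of $p$-adic $L$-functions and generation of Hecke fields by products of modular $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime. We show that the cyclotomic $p$-adic $L$-functions of two distinct newforms, of trivial nebentypus and level prime to $p$, are algebraically independent over $\C_p(T)$. Those of $k$ distinct newforms generate a field of transcendence degree at least $ck$, where $c>0$ is absolute. We also determine the field generated by a product $L_f(\chi)\ov{L_g(\chi)}$ of algebraic central values, for all but finitely many $\chi$ of $p$-power order and conductor. This answers a question of Blomer, Burungale, Michel and Min. The analytic input is a power-saving asymptotic formula for the mixed second moment over a single Galois orbit.
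\end{abstract}

\maketitle

\section{Introduction}

\subsection{Hecke fields and $p$-adic $L$-functions}
The central values of the cyclotomic twists of modular forms are algebraic numbers up to periods. One expects them to satisfy no relations beyond those imposed by Galois equivariance and the functional equation. We study two forms of this expectation: an individual value should have no unexpected symmetry, and the values attached to different forms should be algebraically independent as functions of the twist.

Fix an odd prime $p$. A \emph{newform} will mean a normalized holomorphic cuspidal newform with trivial nebentypus and level prime to $p$. Complex multiplication and inner twists are allowed. Let $\Q_f$ be the field generated by the Fourier coefficients of $f$, and let $\Xw$ be the set of non-trivial Dirichlet characters whose order and conductor are powers of $p$. Shimura \cite{Sh} constructed periods $\Omega_f\in\C^\times$ such that, for $\chi\in\Xw$ and $\sigma\in\Gal(\ov\Q/\Q)$,
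\begin{equation}\label{shimura}
L_f(\chi):=\frac{G(\ov\chi)L(1/2,f\otimes\chi)}{\Omega_f}\in\Q_f(\chi),\qquad L_f(\chi)^\sigma=L_{f^\sigma}(\chi^\sigma).
\end{equation}
Here $G(\ov\chi)$ is the Gauss sum.

Fix an isomorphism $\C\simeq\C_p$. For each newform $f$, of weight $2\kappa$ say, choose a root $\alpha_f$ of $X^2-a_f(p)X+p^{2\kappa-1}$ of valuation less than $2\kappa-1$. The $p$-adic $L$-function through the central point \cite{MTT} is a series $L_p(f,T)\in\C_p[[T]]$, convergent on the open unit disc. We scale it so that
\begin{equation}\label{interp}
L_p(f,\chi(1+p)-1)=(p^{\kappa-1}/\alpha_f)^h\,L_f(\ov\chi)
\end{equation}
for $\chi\in\Xw$ of conductor $p^h$. For an elliptic curve this is the function of Mazur and Swinnerton-Dyer.

Rohrlich \cite{Ro} proved that it is non-zero. Luo and Ramakrishnan \cite{LR} showed that the twisted central values determine $f$, and that together they generate $\Q_f$ over $\Q(\mu_{p^\infty})$. Sun \cite{Su} showed that almost every single value generates $\Q_f(\chi)$ over $\Q(\mu_p)$. Our starting point is the following result of Blomer, Burungale, Michel and Min.

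\begin{thm}[{\cite[Theorem 1.3]{BBMM}}]\label{old}
Suppose that $f$ has neither complex multiplication nor a quadratic inner twist, and that $p>2\max(2,[\Q_f:\Q])$. Then $\Q_f(\chi)=\Q(\mu_p,|L_f(\chi)|^2)$ for all but finitely many $\chi\in\Xw$.
\end{thm}

They ask in \cite[Remark 1.3]{BBMM} for which $\chi$ one has
\begin{equation}\label{question}
\Q_{f,g}(\chi)=\Q\bigl(\mu_p,L_f(\chi)\ov{L_g(\chi)}\bigr),\qquad \Q_{f,g}:=\Q_f\Q_g .
\end{equation}
Their second moment over a Galois orbit of conductor $q$ has an error term $O((\log q)^{16/(3\pi)-1})$, which exceeds the main term when $f\ne g$.

\subsection{Main results}
Linear independence modulo $p$ is known for Kubota--Leopoldt functions \cite{AR}. Our first theorem treats polynomial relations of any degree for modular forms. The main case is weight $2$, where the central values are the only critical values.

\begin{thm}\label{thmA}
There is an absolute constant $c>0$ such that, for any $k\ge2$ distinct newforms $f_1,\dots,f_k$,
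\[
\operatorname{trdeg}_{\C_p(T)}\C_p\bigl(T,L_p(f_1,T),\dots,L_p(f_k,T)\bigr)\ge\max(2,ck).
\]
\end{thm}

\begin{cor}
The $p$-adic $L$-functions of two non-isogenous elliptic curves over $\Q$ with good reduction at $p$ are algebraically independent over $\C_p(T)$. Given newforms $f_1,\dots,f_k$, there are at most $k/c$ newforms $g$ for which $L_p(g,T)$ is algebraic over $\C_p(T,L_p(f_1,T),\dots,L_p(f_k,T))$.
\end{cor}

Thus, among the $k$-tuples drawn from any set of $n$ newforms, the proportion with algebraically dependent $p$-adic $L$-functions is at most $k^2/(cn)$.

\begin{rem}
We expect the transcendence degree always to be $k$, but we do not prove this for $k\ge3$. Our method would need simultaneous lower bounds for several prescribed central values.
\end{rem}

Our second theorem describes the symmetries of a product of two values.

\begin{thm}\label{thmB}
Let $f,g$ be newforms, not necessarily distinct, and let $\nu\ge1$. For all but finitely many $\chi\in\Xw$, every $\sigma\in\Gal(\ov\Q/\Q)$ which fixes $(L_f(\chi)\ov{L_g(\chi)})^\nu$ satisfies
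\[
\{f^\sigma,g^\sigma\}=\{f,g\}\qquad\text{and}\qquad\chi^\sigma\in\{\chi,\ov\chi\}.
\]
\end{thm}

Say that $\sigma$ \emph{swaps} $f$ and $g$ if $f\ne g$, $f^\sigma=g$ and $g^\sigma=f$.

\begin{cor}\label{corB}
{\rm(a)} If no element of $\Gal(\ov\Q/\Q(\mu_{p^\infty}))$ swaps $f$ and $g$, then \eqref{question} holds for all but finitely many $\chi\in\Xw$. Otherwise it holds for none.

{\rm(b)} Suppose that no element of $\Gal(\ov\Q/\Q)$ swaps $f$ and $g$. For all but finitely many $\chi\in\Xw$, the field $\Q(L_f(\chi)\ov{L_g(\chi)})$ is the maximal real subfield of $\Q_{f,g}(\chi)$ if $f,g$ have the same level and root number, and is $\Q_{f,g}(\chi)$ otherwise.
\end{cor}

\subsection{About the proof}
Put
\[
\cL_{f,g}(\chi)=L(1/2,f\otimes\chi)\ov{L(1/2,g\otimes\chi)}.
\]
Theorem \ref{moment} evaluates the average of $\cL_{f,g}(\chi)\ov\chi(b)$ over a Galois orbit of conductor $q$, with error $O(q^{-\delta})$, uniformly for all $b\in\Z_p^\times$. For the family of all primitive characters, a power saving is due to Blomer and Mili\'cevi\'c \cite{BMil}.

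For Theorem \ref{thmB} we use the uniformity in $b$. The twisted moment is small unless $b$ is congruent to a rational number of small height, up to a root of unity. A symmetry $\chi\mapsto\chi^a$ must therefore send many rational numbers to rational numbers, and the six exponentials theorem leads to $a=\pm1$.

For Theorem \ref{thmA} we use the power saving. It shows that $\log|L(1/2,f\otimes\chi)|$ is almost always bounded above by a sum over primes, and is close to that sum with probability bounded below by an absolute constant. These sums are asymptotically independent for different forms. This allows us to make one monomial dominate in a putative relation. The mollifier is of the type introduced by Radziwi\l\l\ and Soundararajan \cite{RS} and Harper \cite{Har}. Its use here is close to the weighted central limit theorems of Bui, Evans, Lester and Pratt \cite{BELP}.

The hard part of the moment is the correlation of two automorphic functions at the points $(a+i)/q$ and $(ab+i)/q$. This is the unipotent mixing problem of Blomer and Michel \cite{BMic}, whose sieve method saves a power of a logarithm. Polynomial equidistribution theorems for products of copies of $\mathrm{SL}_2$ have been obtained by Lindenstrauss, Mohammadi, Wang and Yang \cite{LMW,LMY}, using projection theorems. We give a direct proof of the estimate we need, which uses only the spectral gap and the divisor bound. We show by induction on the scale that very few $p$-adic horocycles correlate with any given bounded sequence (Proposition \ref{sieve}). The induction is analogous to the passage from local to global list decoding in coding theory.

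\subsection{Outline of the paper}
Section \ref{s2} collects standard tools. Section \ref{s3} shows that the main term of the moment determines the pair $\{f,g\}$. Section \ref{s4} proves the correlation estimate, and Section \ref{s5} evaluates the moments. Theorems \ref{thmB} and \ref{thmA} are proved in Sections \ref{s6} and \ref{s7}.

\subsection*{Notations and Definitions}
\begin{itemize}
\item We write $e(x)=\exp(2\pi ix)$. The letter $\ell$ denotes a prime different from $p$.
\item The forms $f,g$ have levels $R,R'$, weights $2\kappa,2\kappa'$ and root numbers $\eps(f),\eps(g)$. Their normalized Hecke eigenvalues $\lambda_f(n),\lambda_g(n)$ are real and, by Deligne's theorem, bounded by the divisor function.
\item $\cR$ is the group of positive rationals prime to $p$. For $r=l_1/l_2$ in lowest terms, $H(r)=\max(l_1,l_2)$.
\item $\langle u\rangle$ is the projection of $u\in\Z_p^\times$ to $1+p\Z_p$.
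\item Throughout, $q=p^h$ with $h$ large. Unless stated otherwise, implied constants may depend on $p$, the forms, $\eps$ and the integer $h_0$ below.
\end{itemize}

\section{Preliminaries}\label{s2}

\subsection{Galois averages}
Fix $h_0\ge1$. For $\chi\in\Xw$ of conductor $q$, put
\[
\cO=\cO(\chi)=\{\chi^a:a\equiv1\mods{p^{h_0}}\},
\]
and let $\E$ denote the average over $\psi\in\cO$. The Galois orbit of $\chi$ over a number field is a disjoint union of such sets, with $h_0$ depending only on the field.

Put $q'=q/p^{h_0}$ and $U=1+q'\Z_p$. Let $\chi_U$ be the restriction of $\chi$ to $U$, extended by zero. The average $\E\,\psi(u)$ equals $\chi(u)$ if $\chi(u)^{p^{h_0}}=1$, and vanishes otherwise. Equivalently,
\begin{equation}\label{orth}
\E\,\psi(u)=\sum_{\xi\in\mu_{p-1}}\chi_U(u/\xi)\qquad(u\in\Z_p^\times).
\end{equation}

As in \cite{Ro,KMN}, we use Ridout's theorem \cite{Ri}. It gives $|r-\xi|_p\gg H(r)^{-5/2}$ for $\xi\in\mu_{p-1}\setminus\{\pm1\}$. Hence, for large $q$,
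\begin{equation}\label{ridout}
\E\,\psi(r)=0\qquad\text{if }r\in\cR\setminus\{1\}\text{ and }H(r)\le q^{1/3}.
\end{equation}

\subsection{Approximate functional equation}
Put
\[
\gamma(u)=\Bigl(\frac{\sqrt{RR'}}{4\pi^2}\Bigr)^u\frac{\Gamma(\kappa+u)\Gamma(\kappa'+u)}{\Gamma(\kappa)\Gamma(\kappa')},\qquad W(y)=\frac1{2\pi i}\int_{(2)}\gamma(u)y^{-u}\frac{du}u .
\]
The root number of $f\otimes\psi$ is $\eps(f)\psi(R)G(\psi)^2/q$. The usual contour shift \cite[\S5.2]{IK} gives
\begin{gather}
\cL_{f,g}(\psi)=\eps(f)\eps(g)\psi(R/R')\,\ov{\cL_{f,g}(\psi)},\label{fe}\\
\cL_{f,g}(\psi)=A_{f,g}(\psi)+\eps(f)\eps(g)\psi(R/R')A_{g,f}(\psi),\label{afe}
\end{gather}
where
\[
A_{f,g}(\psi)=\sum_{p\nmid mn}\frac{\lambda_f(m)\lambda_g(n)}{\sqrt{mn}}\,\psi(m/n)\,W\Bigl(\frac{mn}{q^2}\Bigr).
\]

\subsection{Sums of Hecke eigenvalues}
Let $V,V_1,V_2$ be smooth functions supported in $[1/2,2]$. All bounds involving them depend polynomially on finitely many of their derivatives.

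Voronoi summation and the Weil bound give, for $p\nmid a$,
\begin{equation}\label{voronoi}
\sum_{n\equiv a\mods q}\lambda_g(n)V(n/N)\ll q^{1/2+\eps};
\end{equation}
see for instance \cite[\S5.3]{BBMM}.

For coprime $l_1,l_2\ge1$ and $k\ne0$, Harcos \cite[Theorem 1]{Ha} proves
\begin{equation}\label{harcos}
\sum_{l_2m\pm l_1n=k}\lambda_f(m)\lambda_g(n)V_1(m/M)V_2(n/N)\ll(l_2M+l_1N)^{9/10+\eps}.
\end{equation}
This holds for cusp forms of any level and nebentypus, and the constant is polynomial in the levels \cite[second Addendum to \S1]{Ha}. Apply it to the twists of $g$ by characters modulo $p^j$. We see that one may insert in \eqref{harcos} any function of $n\in(\Z/p^j\Z)^\times$ bounded by $1$, at the cost of a factor $p^{O(j)}$ with an absolute exponent.

Finally, let $\eta\in\Xw\cup\{1\}$ be fixed. Rankin--Selberg theory \cite[Chapter 5]{IK} gives
\begin{equation}\label{rs}
\sum_{\ell\le z}\frac{\lambda_f(\ell)\lambda_g(\ell)\eta(\ell)}{\ell}=\mathbf 1_{f=g,\ \eta=1}\log\log z+O(1).
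\end{equation}
Here we use that $f\otimes\eta$ has non-trivial central character when $\eta\ne1$.

\section{Determination of pairs of newforms}\label{s3}

For $r\in\cR$ and $\Re u>0$ let
\[
D_{f,g}(r;u)=\sum_{\substack{m/n=r\\p\nmid mn}}\frac{\lambda_f(m)\lambda_g(n)}{(mn)^{1/2+u}}.
\]
Up to finitely many Euler factors, $D_{f,g}(1;u)$ is $L(1+2u,f\otimes g)/\zeta(2+4u)$. It continues to $\Re u\ge-1/8$, with polynomial growth on vertical lines. If $f\ne g$ it is holomorphic there and non-zero at $u=0$. If $f=g$ its only singularity is a simple pole at $u=0$.

The Euler factors of $D_{f,g}(1;u)$ are bounded away from zero in this region. Hence, for $r=l_1/l_2$ in lowest terms,
\[
D_{f,g}(r;u)=D_{f,g}(1;u)\,\beta_{f,g}(r;u),\qquad\beta_{f,g}(r;u)\ll(l_1l_2)^{-1/2-\Re u+\eps}.
\]
The function $\beta_{f,g}(r):=\beta_{f,g}(r;0)$ is real, and is multiplicative on rationals with no prime in common. For $\ell\nmid RR'$, the Hecke relations give (cf.\ \cite[Lemma 4.2]{BBMM})
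\begin{equation}\label{beta}
\beta_{f,g}(\ell)=\beta_{g,f}(1/\ell)=\frac{\lambda_f(\ell)-\lambda_g(\ell)/\ell}{\sqrt\ell\,(1-\ell^{-2})}.
\end{equation}

The main term of the moment will be
\begin{equation}\label{cdef}
C_{f,g}(r;q)=\Res_{u=0}\frac{\gamma(u)q^{2u}}{u}\Bigl(D_{f,g}(r;u)+\eps(f)\eps(g)D_{g,f}(rR'/R;u)\Bigr).
\end{equation}
Put $\iota=1$ if $f=g$, and $\iota=0$ otherwise. Then
\begin{equation}\label{cbound}
C_{f,g}(r;q)\ll H(r)^{-1/3}(\log q)^\iota .
\end{equation}
Moreover, for a real number $\rho_{f,g}\ne0$,
\begin{equation}\label{clim}
C_{f,g}(r):=\lim_{q\to\infty}\frac{C_{f,g}(r;q)}{(\log q)^\iota}=\rho_{f,g}\Bigl(\beta_{f,g}(r)+\eps(f)\eps(g)\beta_{g,f}(rR'/R)\Bigr).
\end{equation}

\begin{lem}\label{determ}
{\rm(a)} The function $C_{f,g}$ is not identically zero. If it is proportional to $C_{f',g'}$, then $\{f,g\}=\{f',g'\}$.

{\rm(b)} Suppose that $C_{f,g}(r_0)\ne0$. There are infinitely many $\ell$ with $\ell^{p-1}\not\equiv1\mods{p^2}$ such that $C_{f,g}(r_0\ell)\ne0$ or $C_{f,g}(r_0/\ell)\ne0$.
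\end{lem}

\begin{proof}
(a) Let $\beta_1,\dots,\beta_n$ be attached to distinct ordered pairs of newforms, and let $r_1,\dots,r_n\in\cR$. By \eqref{clim}, it suffices to show that the functions $r\mapsto\beta_j(rr_j)$ are linearly independent.

By \eqref{beta}, the values $\beta_{f,g}(\ell^{\pm1})$ determine $\lambda_f(\ell)$ and $\lambda_g(\ell)$. By \eqref{rs}, we can therefore choose distinct large primes $\ell_j$ and $s_j\in\{\ell_j,1/\ell_j\}$, for $j\ge2$, with $\beta_j(s_j)\ne\beta_1(s_j)$. Let $\tau_s$ denote translation by $s$. Apply $\prod_{j\ge2}(\tau_{s_j}-\beta_j(s_j))$ to a linear relation and evaluate at $r=1/r_1$. By multiplicativity only the first term survives, multiplied by a non-zero number. So its coefficient vanishes, and likewise for the others.

(b) For large $\ell$, \eqref{beta} and \eqref{clim} give
\[
C_{f,g}(r_0\ell)+C_{f,g}(r_0/\ell)=C_{f,g}(r_0)\,\frac{\lambda_f(\ell)+\lambda_g(\ell)}{\sqrt\ell\,(1+1/\ell)}.
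\]
By \eqref{rs}, the sum of $(\lambda_f(\ell)+\lambda_g(\ell))^2/\ell$ over the primes with $\ell^{p-1}\not\equiv1\mods{p^2}$ diverges.
\end{proof}

\section{Correlations of Hecke points}\label{s4}

Fix $R_0$ prime to $p$. Put $G_\infty=\mathrm{PGL}_2^+(\R)$, with a left invariant Riemannian metric, and $Y=\Gamma_0(R_0)\backslash G_\infty$. Let $\|F\|$ be the sum of the supremum and the Lipschitz constant of $F$. Write $z(x,y)=\sm yx01$. For $b\in\Z_p^\times$ put
\[
\Lambda(b,q)=\{(u,w)\in\Z^2:u\equiv bw\mods q\}.
\]
Given $M,N>0$ and a lattice $\Lambda\subset\Z^2$, put
\[
s(\Lambda)=\min_{0\ne(u,w)\in\Lambda}\max\bigl(|u|\sqrt{N/M},\,|w|\sqrt{M/N}\bigr).
\]

\begin{prop}\label{mixing}
Let $F_1,F_2$ be functions on $Y$ with $\|F_1\|,\|F_2\|\le1$ and $\int_YF_2=0$. Put $S=\min(s(\Lambda(b,q)),M,N,q^2/M,q^2/N)$. Then
\[
\frac1q\sum_{\substack{a\mods q\\p\nmid a}}F_1\Bigl(z\Bigl(\frac aq,\frac1M\Bigr)\Bigr)\ov{F_2\Bigl(z\Bigl(\frac{ab}q,\frac1N\Bigr)\Bigr)}\ll_{p,R_0,\eps}q^\eps S^{-10^{-6}}.
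\]
\end{prop}

The proof occupies the remainder of this section.

\subsection{The $p$-adic horocycles}
Let $G_p=\mathrm{PGL}_2(\Q_p)$ and $K=\mathrm{PGL}_2(\Z_p)$, and let $K_j\subset K$ be the kernel of reduction modulo $p^j$. Let $\Gamma_p$ be the projective image of the group of matrices in $\mathrm{GL}_2(\Z[1/p])$ with positive determinant and lower left entry divisible by $R_0$. The space
\[
X=\Gamma_p\backslash(G_\infty\times G_p)
\]
has an invariant probability measure $\mu$, and it is a principal $K$-bundle over $Y$. For functions on $X$, the Lipschitz constant in $\|\cdot\|$ refers to the right action of $G_\infty$. This norm is invariant under $G_p$.

A point $x=(g_\infty,g_p)$ determines the lattice $g_\infty^{-1}(\Z[1/p]^2\cap g_p\Z_p^2)\subset\R^2$ up to scaling. Let $\hgt(x)$ be its covolume divided by the squared length of its shortest non-zero vector. This is the usual height on $Y$, and the injectivity radius at $x$ is $\gg\hgt(x)^{-1}$.

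For $m\ge0$ and $t\in\Z_p$ put $g_{m,t}=\sm{p^m}t01\in G_p$. The coset $g_{m,t}K$ depends only on $t$ modulo $p^m$, and
\begin{equation}\label{semigroup}
g_{l,s}\,g_{m,t}=g_{l+m,\,s+p^lt}.
\end{equation}
If $k\in K_j$ with $j\ge1$, the M\"obius map $t\mapsto k\cdot t$ is a measure preserving bijection of $\Z_p$, and a direct computation gives
\begin{equation}\label{mobius}
k\,g_{m,t}\in g_{m,k\cdot t}K_j .
\end{equation}
Integrals in $t$ are over $\Z_p$, which has mass one.

\begin{lem}\label{cusp}
For $Z\ge1$, the set of $t$ with $\hgt(xg_{l,t})>Z$ has measure
\[
\ll Z^{-1}+\bigl(\hgt(x)/(p^lZ)\bigr)^{1/2}.
\]
\end{lem}

\begin{proof}
Scale the lattice of $x$ to covolume one. The classes $t\mods{p^l}$ give distinct sublattices with cyclic quotient of order $p^l$. A sublattice of height greater than $Z$ contains a vector $p^iv$, with $v$ primitive, $0\le i\le l$ and $|v|^2<p^{l-2i}/Z$. Each such vector lies in $O(p^i)$ of the sublattices. There are $O(1+p^{l-2i}/Z)$ choices of $v$, and none unless $p^{2i}\le p^l\hgt(x)/Z$. Sum over $i$ and divide by $p^l$.
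\end{proof}

The one-dimensional subrepresentations of $L^2(X)$ are spanned by $1$ and by $\omega$, the Legendre symbol of the unit part of $\det g_p$. Let $L^2_{00}$ be their orthogonal complement. We use the spectral gap in the following form (\cite{GJ}, \cite[\S9.1]{Ve}). If $v\in L^2_{00}$ and $w\in L^2(X)$ are fixed by $K_j$, and $g\in Kg_{m,0}K$, then
\begin{equation}\label{gap}
|\langle gv,w\rangle|\ll p^{3j-m/5}\|v\|_2\|w\|_2 .
\end{equation}

\begin{lem}\label{equi}
Let $j\ge1$, and let $\Psi$ be a $K_j$-invariant function on $X$ with $\|\Psi\|\ll1$. Then
\[
\Bigl|\int\Psi(xg_{m,t})\,dt\Bigr|\le\Bigl|\int_X\Psi\Bigr|+\Bigl|\int_X\omega\Psi\Bigr|+O\bigl(\hgt(x)\,p^{2j-m/13}\bigr).
\]
\end{lem}

\begin{proof}
After subtracting the projections to $1$ and $\omega$, we may assume that $\Psi\in L^2_{00}$. The function $\Phi(x)=\int\Psi(xg_{m,t})dt$ is $K_j$-invariant by \eqref{mobius}. Applying \eqref{gap} with $w=\Phi$ gives $\|\Phi\|_2\ll p^{3j-m/5}$.

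Since $\|\Phi\|\ll1$, we have $|\Phi|\ge|\Phi(x)|/2$ on a set of measure $\gg p^{-3j}(|\Phi(x)|/\hgt(x))^3$. Hence $|\Phi(x)|^5\ll\hgt(x)^3p^{9j-2m/5}$, which suffices.
\end{proof}

\begin{lem}\label{almost}
Let $\hgt(x)\le p^{m/100}$, $1\le d\le m/100$ and $k\in K_{m-d}\setminus K_{m-d+1}$. Then
\[
\int F_2(xg_{m,t})\ov{F_2(xkg_{m,t})}\,dt\ll p^{-d/5}.
\]
\end{lem}

\begin{proof}
We have $k\cdot t\equiv t+p^{m-d}Q(t)\mods{p^m}$, where $Q\in\Z_p[t]$ has degree at most $2$ and is non-zero modulo $p$. For $0\le s<p^d$ put
\[
n_s=\sm1{p^{-d}Q(s)}01,\qquad\Psi_s(y)=F_2(y)\ov{F_2(yn_s)}.
\]
If $t\equiv s\mods{p^d}$, then $kg_{m,t}K=g_{m,t}n_sK$. By \eqref{semigroup}, our integral equals
\[
p^{-d}\sum_s\int\Psi_s(xg_{d,s}\,g_{m-d,t})\,dt .
\]

The function $\Psi_s$ is $K_{2d}$-invariant, and $\hgt(xg_{d,s})\le p^d\hgt(x)$. So the error term in Lemma \ref{equi} is $\ll\hgt(x)p^{6d-m/13}\le p^{-d/5}$.

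The integrals of $\Psi_s$ and $\omega\Psi_s$ are matrix coefficients of $F_2\in L^2_{00}$. By \eqref{gap} they are $\ll(1+|p^{-d}Q(s)|_p)^{-2/5}$. This is $\ll p^{-d/5}$ unless $|Q(s)|_p\le p^{-d/2}$, which happens for a proportion $O(p^{-d/4})$ of the $s$.
\end{proof}

\subsection{The key bound}
A \emph{sequence of level $m$} is a function $\alpha$ on $\Z/p^m\Z$ with $|\alpha|\le1$. Put
\[
\Phi_\alpha(x)=\int\alpha(t)F_2(xg_{m,t})\,dt .
\]
This function is $K_m$-invariant, and $\|\Phi_\alpha\|\le1$. We first count its large values locally, by the Hal\'asz--Montgomery method.

\begin{lem}\label{local}
Let $\hgt(x)\le p^{m/100}$, $l\le m/200$ and $0<\eta\le1$. There are $O(\eta^{-30})$ classes $k\in K_{m-2l}/K_m$ with $|\Phi_\alpha(xk)|\ge\eta$.
\end{lem}

\begin{proof}
Let $k_1,\dots,k_n$ be these classes. By Cauchy--Schwarz,
\[
n^2\eta^2\le\sum_{i,i'}\Bigl|\int F_2(xk_ig_{m,t})\ov{F_2(xk_{i'}g_{m,t})}\,dt\Bigr|.
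\]
Let $d\le2l$. For each $i$, at most $p^{3d}$ indices $i'$ have $k_i^{-1}k_{i'}\in K_{m-d}$, and Lemma \ref{almost} applies to the others. Thus $n\eta^2\le p^{3d}+O(np^{-d/5})$. This is also true for $d>2l$, because $n\le p^{6l}$. Choose $p^d$ comparable to a large constant multiple of $\eta^{-10}$.
\end{proof}

\begin{prop}\label{sieve}
Let $\eta=p^{-m/10^5}$. Uniformly for all sequences $\alpha$ of level $m$,
\[
\mu\{x\in X:\hgt(x)\le2\eta^{-2},\ |\Phi_\alpha(x)|\ge\eta\}\ll p^{-3m+2m/3}.
\]
\end{prop}

\begin{proof}
We may assume that $m$ is large. Put $Z=2\eta^{-2}$, and
\[
\Sigma(\alpha,\tau)=\{x:\hgt(x)\le Z,\ |\Phi_\alpha(x)|\ge\tau\},\qquad v_n(\tau)=p^{3n}\sup_\alpha\mu(\Sigma(\alpha,\tau)),
\]
where the supremum is over sequences of level $n$. We claim that
\begin{equation}\label{recursion}
v_n(\tau)\ll\tau^{-31}v_{n-l}(\tau/2),\qquad l=\lfloor n/200\rfloor,
\end{equation}
whenever $m/6\le n\le m$ and $2^{-400}\eta\le\tau\le\eta$.

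Let $\alpha$ have level $n$, and put $\Sigma=\Sigma(\alpha,\tau)$. For $0\le s<p^l$, the sequence $\alpha_s(t)=\alpha(s+p^lt)$ has level $n-l$. By \eqref{semigroup},
\[
\Phi_\alpha(x)=p^{-l}\sum_s\Phi_{\alpha_s}(xg_{l,s}).
\]
If $x\in\Sigma$, a proportion at least $\tau/2$ of the summands have modulus at least $\tau/2$. By Lemma \ref{cusp}, the proportion of $s$ with $\hgt(xg_{l,s})>Z$ is $\ll Z^{-1}+p^{-l/2}\ll\eta^2$. So $x$ lies in
\[
\Sigma_s:=\Sigma(\alpha_s,\tau/2)\,g_{l,s}^{-1}
\]
for a proportion at least $\tau/4$ of the $s$. It follows that
\[
\mu(\Sigma)\le4\tau^{-1}\max_s\mu(\Sigma\cap\Sigma_s).
\]

The set $\Sigma_s$ is invariant under $J=g_{l,s}K_{n-l}g_{l,s}^{-1}$. We have $K_n\subset J\subset K_{n-2l}$, and $[J:K_n]=p^{3l}$ because $G_p$ is unimodular. By Lemma \ref{local}, $\Sigma$ occupies a proportion $O(\tau^{-30}p^{-3l})$ of every $J$-orbit. Therefore
\[
\mu(\Sigma\cap\Sigma_s)\ll\tau^{-30}p^{-3l}\mu(\Sigma_s)\le\tau^{-30}p^{-3n}v_{n-l}(\tau/2).
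\]
This proves \eqref{recursion}.

Starting from $n=m$, at most $400$ applications of \eqref{recursion} reach a level $n\le m/6$. There $v_n\le p^{m/2}$ trivially. Hence $v_m(\eta)\ll\eta^{-12400}p^{m/2}\le p^{2m/3}$.
\end{proof}

\subsection{Proof of Proposition \ref{mixing}}
We may assume that $S$ is large. Let $m$ be maximal with $p^{2m}\le S$, and put $\eta=p^{-m/10^5}$ and $q_0=q/p^m$. Minkowski's theorem gives $S\le\sqrt q$, so $m\le h/4$. We prove the bound $O(q^\eps\eta)$.

For $0<a<q_0$ with $p\nmid a$, define points of $X$ by
\[
x_1(a)=\bigl(z(0,q/M),\,g_{h-m,a}\bigr),\qquad x_2(a)=\bigl(z(0,q/N),\,\sm b001g_{h-m,a}\bigr).
\]
For an integer $t$, put $a'=-(a+q_0t)$. The images in $Y$ of $x_1(a)g_{m,t}$ and $x_2(a)g_{m,t}$ are $z(a'/q,1/M)$ and $z(a'b/q,1/N)$. We must therefore bound the average over $a$ of $\Theta(x_1(a),x_2(a))$, where
\[
\Theta(x_1,x_2)=\int\ov{F_1(x_1g_{m,t})}\,F_2(x_2g_{m,t})\,dt .
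\]
By \eqref{mobius}, $\Theta$ is invariant under the diagonal action of $K_1$.

\emph{Step 1: few relative positions give a large correlation.}
The points $z(0,q/M)$ and $z(0,q/N)$ have height at most $q/S\le q_0p^{-m}$. By Lemma \ref{cusp}, after discarding a proportion $O(\eta)$ of the $a$, both $x_i(a)$ have height at most $\eta^{-2}$.

Let $\mathcal B\subset G_\infty$ be the ball about $1$ whose radius is a small constant times $\eta^2$. Cover $\{\hgt\le\eta^{-2}\}$ by $O(\eta^{-6})$ sets $y\mathcal BK_1$ with $\hgt(y)\le\eta^{-2}$. Fix two centres $y_1,y_2$, and consider those $a$ for which
\begin{equation}\label{cell}
x_1(a)\in y_1\mathcal Bk_1,\qquad x_2(a)\in y_2\mathcal Bk_2,\qquad k_1,k_2\in K_1 .
\end{equation}
With $\alpha(t)=\ov{F_1(y_1g_{m,t})}$ and $k=k_2k_1^{-1}$, we have
\[
\Theta(x_1(a),x_2(a))=\Phi_\alpha(y_2k)+O(\eta^2).
\]

Call $k\in K_1/K_m$ \emph{bad} if $|\Phi_\alpha(y_2k)|\ge2\eta$. The sets $y_2\mathcal BkK_m$ are disjoint and have measure $\gg\eta^6p^{-3m}$. For bad $k$ they lie in the set of Proposition \ref{sieve}. So there are $O(\eta^{-6}p^{2m/3})$ bad classes.

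\emph{Step 2: each relative position is rare.}
We claim that, for given $y_1,y_2$ and $kK_m$, the number of $a$ satisfying \eqref{cell} is
\begin{equation}\label{rare}
\ll q^\eps\eta^{-4}q_0p^{-m}.
\end{equation}
Represent $y_i$ by $(y_{i,\infty},\kappa_i)$, where $\kappa_i\in K$ and $y_{i,\infty}$ has determinant one and entries $O(\eta^{-1})$. By \eqref{cell}, there are $A_1,A_2\in\Gamma_p$ with
\begin{align*}
z(0,q/M)&\in A_1y_{1,\infty}\mathcal B,& g_{h-m,a}&=A_1\kappa_1k_1,\\
z(0,q/N)&\in A_2y_{2,\infty}\mathcal B,& \sm b001g_{h-m,a}&=A_2\kappa_2k_2 .
\end{align*}
By the equations on the right, we may take $A_1,A_2$ to be integer matrices of determinant $q_0$, whose columns are bases of $\Lambda(a,q_0)$ and $\Lambda(ab,q_0)$. One column $(u_1,w_1)$ of $A_1$ has $p\nmid w_1$, and this column determines $a$. Let $(u_2,w_2)$ be the first column of $A_2$.

The relations on the left give
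\[
u_1\ll\eta^{-1}\sqrt{q_0q/M},\qquad w_1\ll\eta^{-1}\sqrt{q_0M/q},
\]
and the same bounds for $u_2,w_2$ with $N$ in place of $M$. Since $p^{2m}\le S$, all four numbers are smaller than $q_0$ in absolute value. As $a$ and $b$ are units, none of them is zero.

The matrix $A_2^{-1}\sm b001A_1\in\mathrm{GL}_2(\Z_p)$ has determinant $b$ and projective class $\kappa_2k\kappa_1^{-1}$. It is therefore determined modulo $p^m$ up to sign. One of the entries of its second row is $(u_2w_1-bu_1w_2)/q_0$. Hence the pair $(u_2w_1,u_1w_2)$ lies in one of four fixed cosets of $\Lambda(b,q)$. It also satisfies
\[
u_2w_1\ll\eta^{-2}q_0\sqrt{M/N},\qquad u_1w_2\ll\eta^{-2}q_0\sqrt{N/M}.
\]
The number of such pairs is
\[
\ll\frac{\eta^{-4}q_0^2}{q}+\frac{\eta^{-2}q_0}{s(\Lambda(b,q))}+1\ll\eta^{-4}q_0p^{-m}.
\]
By the divisor bound, each pair arises from $O(q^\eps)$ columns $(u_1,w_1)$. This proves \eqref{rare}.

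Now sum \eqref{rare} over $y_1,y_2$ and the bad classes. The proportion of $a$ leading to a bad class is $\ll q^\eps\eta^{-22}p^{-m/3}\le q^\eps\eta$. For the remaining $a$ we have $\Theta(x_1(a),x_2(a))\ll\eta$. \qed

\section{Moments over a Galois orbit}\label{s5}

\subsection{The second moment}

\begin{thm}\label{moment}
There are absolute constants $0<\delta<\theta\le1/12$ such that, for any newforms $f,g$, uniformly in $b\in\Z_p^\times$ and in $\chi\in\Xw$ of conductor $q$,
\[
\E\,\cL_{f,g}(\psi)\ov\psi(b)=\sum_{\substack{r\in\cR\\H(r)\le q^\theta}}C_{f,g}(r;q)\,\E\,\psi(r/b)+O(q^{-\delta}).
\]
For large $q$ at most one term of the sum is non-zero. If $b\in\cR$ and $H(b)\le q^\theta$, the sum is $C_{f,g}(b;q)$.
\end{thm}

\begin{proof}
The last two assertions follow from \eqref{ridout}. By \eqref{afe} and \eqref{orth}, it suffices to evaluate, for every $b\in\Z_p^\times$,
\begin{equation}\label{Sb}
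\sum_{p\nmid mn}\frac{\lambda_f(m)\lambda_g(n)}{\sqrt{mn}}\,W\Bigl(\frac{mn}{q^2}\Bigr)\chi_U\Bigl(\frac m{bn}\Bigr).
\end{equation}
This sum is supported on $\Lambda=\Lambda(b,q')$.

At most one ratio $r=m/n$ with $H(r)\le q^\theta$ occurs. Shifting the contour in $W$ to $\Re u=-1/8$ shows that it contributes
\[
\chi_U(r/b)\Res_{u=0}\frac{\gamma(u)q^{2u}}uD_{f,g}(r;u)+O(q^{-1/4}).
\]
These terms give the stated main term. In the second half of \eqref{afe} the height condition falls on $rR'/R$ instead of $r$. This affects $O(1)$ terms, each of size $O(q^{-\theta/3})$.

For the other terms, take smooth dyadic partitions $m\asymp M$, $n\asymp N$, and separate the variables in $W$ by Mellin inversion on $\Re u=\eps$. We may assume that $MN\le q^{2+\eps}$. Put
\[
\mathcal S=\frac1{\sqrt{MN}}\sum_{p\nmid mn}\lambda_f(m)\lambda_g(n)V_1(m/M)\ov{V_2(n/N)}\,\chi_U\Bigl(\frac m{bn}\Bigr),
\]
and let $\mathcal S^*$ be the subsum with $H(m/n)>q^\theta$. We must bound $\mathcal S^*$. Note that the terms with a given reduced ratio $l_1/l_2$ contribute
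\begin{equation}\label{line}
O\bigl(q^\eps(l_1l_2)^{-1/2}\bigr).
\end{equation}
In each of the following cases we exclude the preceding ones.

\emph{Case 1: $MN\le q^{2-\theta}$.} The points of $\Lambda$ in $[-2M,2M]\times[-2N,2N]$ either number $O(MN/q)$, or lie on one line through the origin. Using \eqref{line} in the latter situation, we get $\mathcal S^*\ll q^{\eps-\theta/2}$.

\emph{Case 2: $\min(M,N)\le q^{1/4}$.} Say $M\le q^{1/4}$. Then $\mathcal S^*=\mathcal S$. Applying \eqref{voronoi} for each $m$ gives
\[
\mathcal S\ll q^{1/2+\eps}\sqrt{M/N}\ll q^{-1/5}.
\]

\emph{Case 3: $s(\Lambda)\ge q^{\theta/2}$.} If a ratio $l_1/l_2$ occurs in $\mathcal S$, then $(l_1,l_2)\in\Lambda$ and $l_1/l_2\asymp M/N$, so that $s(\Lambda)\ll\sqrt{l_1l_2}$. By \eqref{line}, $\mathcal S-\mathcal S^*\ll q^{\eps-\theta/2}$.

The function $\chi_U$ is the average of all characters modulo $q$ which agree with $\chi$ on $U$. These characters are primitive. Expanding them by Gauss sums gives
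\[
\mathcal S=\sum_{v\in U/(1+q\Z_p)}\frac{\chi(v)}q\sum_{\substack{a\mods q\\p\nmid a}}B_1(a)\ov{B_2(vba)},
\]
where $B_1(a)=M^{-1/2}\sum_m\lambda_f(m)V_1(m/M)e(am/q)$, and $B_2$ is defined likewise with $g,V_2,N$.

Let $R_0=RR'$, and let $\phi_f$ be the lift of $f$ to $Y$, so that $\phi_f(z(x,y))=y^\kappa f(x+iy)$. Define a Schwartz function $\Upsilon$ and a function $F_1$ by
\[
\int_\R\Upsilon(\tau)e(y\tau)\,d\tau=V_1(y)y^{1/2-\kappa}e^{2\pi y},\qquad F_1(g)=\int_\R\Upsilon(\tau)\phi_f(g\,z(\tau,1))\,d\tau .
\]
Then $F_1$ has mean zero, $\|F_1\|\ll\int|\Upsilon(\tau)|(1+\tau^2)\,d\tau$, and $B_1(a)=F_1(z(a/q,1/M))$. The same construction applies to $B_2$. Since $\Lambda(vb,q)\subset\Lambda$, Proposition \ref{mixing} applies with $S\ge q^{\theta/2}$. It gives $\mathcal S\ll q^{\eps-\theta/(2\cdot10^6)}$.

\emph{Case 4: $s(\Lambda)<q^{\theta/2}$.} Let $(u_0,w_0)\in\Lambda$ attain the minimum. As $M,N>q^{1/4}$, both coordinates are smaller than $q'$ in absolute value. So they are non-zero and have the same $p$-adic valuation $i$. It follows that $|u_0w_0|\le q^\theta$ and $M,N\le q^{1+\theta}$.

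Write $u_0/w_0=\pm l_1/l_2$ in lowest terms. For every term of $\mathcal S$, the integer $k=l_2m\mp l_1n$ is divisible by $q'/p^i$. The terms of $\mathcal S^*$ are exactly those with $k\ne0$, and there are $O(q^{3\theta})$ possible values of $k$. For fixed $k$ we have
\[
\frac mn=\pm\frac{l_1}{l_2}+\frac{k}{l_2n},
\]
so $\chi_U(m/bn)$ depends only on $n$ modulo $p^{i+h_0}$. By \eqref{harcos} and the paragraph following it, $\mathcal S^*\ll q^{-1/10+O(\theta)}$, with an absolute constant in the exponent.

Choose $\theta$ so small that this is $O(q^{-1/20})$, and take $\delta=\theta/10^7$.
\end{proof}

\subsection{The first moment}
The next estimate is of the type used in \cite{Ro,LR}.

\begin{lem}\label{first}
For $r\in\cR$ with $H(r)\le q^{1/12}$,
\[
\E\,L(1/2,f\otimes\psi)\ov\psi(r)=\mathbf 1_{r\in\Z}\,\lambda_f(r)r^{-1/2}+O(q^{-1/10}).
\]
\end{lem}

\begin{proof}
By the functional equation, we may replace $L(1/2,f\otimes\psi)$ by its Dirichlet series smoothly truncated at $q^3$, with error $O(q^{-1})$. After averaging, $n$ is confined to $O(1)$ unit classes modulo $q$.

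Among the $n\le q^{1/4}$, only $n=r$ can survive, by \eqref{ridout}. A dyadic range $n\asymp N$ with $q^{1/4}\ll N\le q^{3/2}$ contributes $\ll q^\eps(1+N/q)N^{-1/2}\ll q^{\eps-1/8}$. For larger $N$, \eqref{voronoi} gives $O(q^{\eps-1/4})$.
\end{proof}

\section{Generation of Hecke fields}\label{s6}

We use the $p$-adic six exponentials theorem (\cite[Appendix]{La}, \cite{Se}). If $x_1,x_2\in\Z_p$ are linearly independent over $\Q$, and so are $y_1,y_2,y_3\in p\Z_p$, then one of the numbers $\exp_p(x_iy_j)$ is transcendental.

By \eqref{shimura}, applied to complex conjugation,
\[
\Pi(\chi):=L_f(\chi)\ov{L_g(\chi)}=L_f(\chi)L_g(\ov\chi)=\frac{q}{\Omega_f\Omega_g}\,\cL_{f,g}(\chi).
\]

\begin{proof}[Proof of Theorem \ref{thmB}]
Suppose that there is a sequence of counterexamples $(\chi,\sigma)$ with $q\to\infty$. Write $\chi^\sigma=\chi^a$ with $a\in\Z_p^\times$. Passing to a subsequence, we may assume that $f'=f^\sigma$ and $g'=g^\sigma$ are fixed, that $\Pi(\chi)^\sigma=\zeta\Pi(\chi)$ for a fixed $\zeta\in\mu_\nu$, and that $a\to a_\infty\in\Z_p^\times$.

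Let $F$ be a number field containing $\zeta$ and the coefficients of $f,g,f',g'$. Choose $h_0$ so that the image of $\Gal(\ov\Q/F)$ under the cyclotomic character contains $1+p^{h_0}\Z_p$. Conjugating over $F$, we obtain a constant $B\ne0$ such that
\begin{equation}\label{relation}
\cL_{f',g'}(\psi^a)=B\,\cL_{f,g}(\psi)\qquad(\psi\in\cO(\chi)).
\end{equation}

Fix $r\in\cR$ with $C_{f,g}(r)\ne0$. Multiply \eqref{relation} by $\ov\psi(r)(\log q)^{-\iota}$ and average. Note that $\iota$ is the same for both pairs of forms. The right side tends to $BC_{f,g}(r)\ne0$.

On the left, apply Theorem \ref{moment} to $\cO(\chi^a)$ with $b=\langle r\rangle^{1/a}$. Some term $r'$ must contribute, and $H(r')$ is bounded by \eqref{cbound}. Along a further subsequence, $r'$ and
\[
\zeta_r:=\chi(r')^a\,\ov\chi(r)\in\mu_{p^{h_0}}
\]
are constant. In the limit,
\begin{equation}\label{limit}
a_\infty\log_pr'=\log_pr,\qquad\zeta_r\,C_{f',g'}(r')=B\,C_{f,g}(r).
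\end{equation}

Apply this to $r_0$ and to three numbers $r_j=r_0\ell_j^{\pm1}$ provided by Lemma \ref{determ}, with $\ell_1,\ell_2,\ell_3$ large and distinct. The numbers $y_j=\log_pr_j$, for $j=1,2,3$, are linearly independent over $\Q$. Both $\exp_p(y_j)=\langle r_j\rangle$ and $\exp_p(y_j/a_\infty)=\langle r'_j\rangle$ are algebraic. So $a_\infty$ is rational, and $r'_j=r_j^{1/a_\infty}$. Since $\ell_1$ occurs in $r_1$ with exponent $\pm1$, we get $1/a_\infty\in\Z$. Reversing the roles of the two sides of \eqref{relation} gives $a_\infty\in\Z$. Thus $a_\infty=\pm1$.

By \eqref{limit}, the quotient $\zeta_{r_1}/\zeta_{r_0}$ is real. It has odd order, so it equals $1$. This says that $\chi(\ell_1)^{aa_\infty-1}=1$. As $\ell_1^{p-1}\not\equiv1\mods{p^2}$, the value $\chi(\ell_1)$ generates the image of $\chi$. Hence $\chi^\sigma=\chi^{a_\infty}\in\{\chi,\ov\chi\}$.

The left side of \eqref{relation} is now $\cL_{f',g'}(\psi)$ or $\cL_{g',f'}(\psi)$. By Theorem \ref{moment}, one of $C_{f',g'}$ and $C_{g',f'}$ equals $BC_{f,g}$. Lemma \ref{determ}(a) gives $\{f',g'\}=\{f,g\}$. This contradicts the choice of the sequence.
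\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
Let $q$ be large. Theorem \ref{thmB} implies that $\Pi(\chi)\ne0$. By \eqref{fe}, $\Pi(\chi)$ is real exactly when $R=R'$ and $\eps(f)=\eps(g)$.

In (b), Theorem \ref{thmB} shows that the stabilizer of $\Pi(\chi)$ acts on $\Q_{f,g}(\chi)$ through the group generated by complex conjugation. This gives the assertion.

In (a), an automorphism fixing $\mu_p$ and $\Pi(\chi)$ fixes $\chi$, and either fixes or swaps the two forms. If swaps occur for arbitrarily large $q$, compactness gives a swap fixing $\mu_{p^\infty}$. Conversely, let $\sigma$ be such a swap. Conjugate forms have the same level and root number, so $\Pi(\chi)^\sigma=\ov{\Pi(\chi)}=\Pi(\chi)$ for every $\chi\in\Xw$. Then \eqref{question} fails.
\end{proof}

\section{Algebraic independence}\label{s7}

In this section $h_0=1$, and $\mathbb P$ is the uniform probability measure on $\cO$. The constants in $O(\cdot)$ and $\ll$ are \emph{absolute}, provided that $q$ is large in terms of $p$ and the forms.

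\subsection{The random model}
Let $\X(\ell)$ be independent variables, uniform on the unit circle, extended multiplicatively to $\cR$. Write $\mathbf E$ for their expectation and $\|\cdot\|_2$ for the corresponding norm. Put
\[
L_\ell(u,\X)=\sum_{n\ge0}\frac{\lambda_f(\ell^n)\X(\ell)^n}{\ell^{n(1/2+u)}},\qquad L_{\le z}=\prod_{\ell\le z}L_\ell .
\]
Let $D_{>z}(u)$ be $D_{f,f}(1;u)$ with the Euler factors at $\ell\le z$ removed.

Call $w(\X)=\sum_rw_r\X(r)$ \emph{short} if it is supported on $H(r)\le q^\delta$ and $\sum|w_r|\le q^{\delta/2}$. Suppose that $w$ is short and involves only primes $\ell\le z$. Then \eqref{ridout}, Lemma \ref{first} and Theorem \ref{moment} give
\begin{align}
\E\,w(\psi)&=\mathbf E\,w(\X),\label{m0}\\
\E\,L(1/2,f\otimes\psi)w(\psi)&=\mathbf E\,L_{\le z}(0,\X)w(\X)+o(1),\label{m1}\\
\E\,\cL_{f,f}(\psi)w(\psi)&=2\Res_{u=0}\frac{\gamma(u)q^{2u}}uD_{>z}(u)\,\mathbf E\,L_{\le z}(u,\X)L_{\le z}(u,\ov\X)w(\X)+o(1).\label{m2}
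\end{align}

We also have, for $z\le q$ tending to infinity,
\begin{equation}\label{tail}
D_{>z}(u)\ll\frac{\log q}{\log z}\qquad\text{when }|u|=\frac1{\log q}.
\end{equation}
Indeed, put $u_0=1/\log z$. By Deligne's bound, $D_{>z}(u_0)\ll1$, and the Euler products over $\ell\le z$ at $u$ and at $u_0$ are comparable. The simple pole at $0$ gives $|D_{f,f}(1;u)/D_{f,f}(1;u_0)|\sim\log q/\log z$.

\subsection{The mollifier}
Let $z_0=q^{\delta/10}$ and $z_j=z_0^{\exp(-j)}$. Let $\mathcal P_j$ be the set of primes $\ell\in(z_{j+1},z_j]$, so that $\sum_{\ell\in\mathcal P_j}1/\ell\ll1$. Put $E_j=\prod_{\ell\in\mathcal P_j}L_\ell$.

The inverse $E_j(0,\X)^{-1}$ is a polynomial in the $\X(\ell)$. Let $M_j(\X)$ be its part of total degree at most $j$. By Cauchy's formula,
\begin{equation}\label{cauchy}
E_j(0,\X)^{-1}-M_j(\X)=\frac1{2\pi i}\oint_{|t|=2}E_j(0,t\X)^{-1}\frac{dt}{t^{j+1}(t-1)},
\end{equation}
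where $t\X$ means that each $\X(\ell)$ is multiplied by $t$.

Let $|u|\le1/\log q$. Each Euler factor of $E_j(u,\X)E_j(0,t\X)^{-1}$ has mean $1$ and variance $O(1/\ell)$ for $|t|=2$. For $t=1$ the variance is $O(|u|^2(\log\ell)^2/\ell)$. Hence \eqref{cauchy} gives
\begin{equation}\label{block}
\mathbf E\,E_j(u,\X)M_j(\X)=1,\qquad\|E_j(u,\X)M_j(\X)\|_2\le1+O(2^{-j}).
\end{equation}

Let $J=\lfloor\log\log\log q\rfloor$, and put
\[
M^\sharp=\prod_{j<J}M_j,\qquad M^\flat=\prod_{j\ge J}M_j,\qquad M=M^\sharp M^\flat .
\]
These Dirichlet polynomials have bounded coefficients and length at most $\prod_jz_j^j\le z_0$. Their squared moduli are therefore short.

Write $L=L(1/2,f\otimes\psi)$. Apply \eqref{m2} with $z=z_0$ and with $z=z_J$, and estimate the residue on the circle $|u|=1/\log q$. By Cauchy--Schwarz, \eqref{tail} and \eqref{block}, there is an absolute constant $C_0$ such that
\begin{equation}\label{second}
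\E|LM|^2\le C_0,\qquad\E|LM^\flat|^2\ll\exp(J).
\end{equation}
By \eqref{m0}, we also have $\E|M^\sharp|^2\le\exp(O(J))$.

Finally, let $w$ involve only primes $\ell\le z_J$, with $Mw$ short and $\|w\|_2$ bounded. By \eqref{block}, $\|L_{\le z_J}(0,\X)M^\flat-1\|_2=o(1)$. Using \eqref{m1} and the independence of the blocks, we obtain
\begin{equation}\label{weighted}
\E\,LMw=\mathbf E\,w+o(1).
\end{equation}

\subsection{Sizes of central values}
Let $f_1,\dots,f_k$ be distinct newforms. Put $\Delta=(\frac12\log\log q)^{1/2}$, and
\[
Y_i(\psi)=\frac{\log|L(1/2,f_i\otimes\psi)|}{\Delta},\qquad P_i(\psi)=\frac1\Delta\,\Re\sum_{\ell\le z_J}\frac{\lambda_{f_i}(\ell)\psi(\ell)}{\sqrt\ell}.
\]
Let $\mathcal A_i\subset\cO$ be the set on which $|LM|\ge1/2$ for the form $f_i$.

\begin{prop}\label{sizes}
As $q\to\infty$, the following hold.
\begin{enumerate}
\item The vector $P=(P_1,\dots,P_k)$ converges in law to a standard Gaussian.
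\item Outside a set of probability $o(1)$, we have $Y_i\le P_i+o(1)$, and $Y_i=P_i+o(1)$ on $\mathcal A_i$.
\item $\mathbb P(\mathcal A_i)\ge1/(4C_0)-o(1)$.
\item For every non-empty open $\Omega\subset\R^k$, $\liminf\mathbb P(\mathcal A_i\cap\{P\in\Omega\})>0$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $z_J=q^{o(1)}$, every fixed polynomial in $P$ is short, and so is its product with $M$. By \eqref{m0} and \eqref{rs}, the moments of $P$ converge to the Gaussian moments. This proves (1).

For (2), take $f=f_i$ and put $S_j=\sum_{\ell\in\mathcal P_j}\lambda_f(\ell)\psi(\ell)\ell^{-1/2}$. Then $\E|S_j|^2\ll1$. So outside a set of probability $O(1/J)$, we have $|S_j|\le j/10$ for all $j\ge J$. For such $\psi$ and $j$, \eqref{cauchy} gives
\[
|E_j(0,\psi)M_j(\psi)-1|\ll2^{-j}\exp(3|S_j|)\le(3/4)^j .
\]
Hence $\log|M^\flat|=-\log|L_{\le z_J}(0,\psi)|+o(1)$. In the last logarithm, the squares of primes have bounded mean square and the higher powers are bounded. Thus $\log|M^\flat|=-\Delta P_i+o(\Delta)$ with probability $1-o(1)$.

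By Markov's inequality, $|LM^\flat|$ and $|M^\sharp|$ are at most $\exp(\sqrt\Delta)$ with probability $1-o(1)$. On $\mathcal A_i$ we also have $|LM^\flat|\ge1/(2|M^\sharp|)$. This proves (2).

Now let $\phi:\R^k\to[0,1]$ be continuous, with Gaussian mean $I$. Polynomials are dense in the Gaussian $L^2$-space. So \eqref{weighted}, the first bound in \eqref{second} and the convergence of moments give $\E\,LM\phi(P)\to I$. The complement of $\mathcal A_i$ contributes at most $I/2+o(1)$. By Cauchy--Schwarz,
\[
\mathbb P(\mathcal A_i\cap\{\phi(P)\ne0\})\ge\frac{I^2}{4C_0}-o(1).
\]
Take $\phi=1$ for (3), and $\phi\ne0$ supported in $\Omega$ for (4).
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}
Consider a non-trivial relation
\begin{equation}\label{poly}
\sum_{\mathbf n}Q_{\mathbf n}(T)\prod_iL_p(f_i,T)^{n_i}=0,
\end{equation}
where $\mathbf n$ runs over a finite set and the $Q_{\mathbf n}\in\C_p[T]$ are non-zero. Evaluate it at $T=\psi(1+p)-1$, and regard the result as an identity in $\C$.

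The complex absolute value of $\alpha_f$ is $p^{\kappa-1/2}$. By \eqref{interp},
\[
|L_p(f_i,\psi(1+p)-1)|=|L(1/2,f_i\otimes\psi)|/|\Omega_{f_i}|.
\]
Also $\psi(1+p)$ equidistributes on the unit circle. Hence, with probability $1-o(1)$, the term of index $\mathbf n$ in \eqref{poly} has modulus
\begin{equation}\label{size}
\exp\Bigl(\Delta\sum_in_iY_i+o(\Delta)\Bigr).
\end{equation}
We reach a contradiction as soon as, with probability bounded below, one sum $\sum_in_iY_i$ exceeds all the others by a fixed amount.

\emph{The bound $ck$.} Put $c=1/(5C_0)$. By Proposition \ref{sizes}(3), a character lies in at least $ck$ of the sets $\mathcal A_i$ with probability at least $1/(20C_0)-o(1)$. So there is a set $I\subset\{1,\dots,k\}$ with $|I|\ge ck$ such that $\mathbb P(\bigcap_{i\in I}\mathcal A_i)$ is bounded below along a sequence of conductors.

Suppose that \eqref{poly} involves only the $f_i$ with $i\in I$. On $\bigcap_{i\in I}\mathcal A_i$ we may replace $Y_i$ by $P_i$ in \eqref{size}, by (2). By (1), the limiting probability that two of the sums $\sum_in_iP_i$ differ by less than $\tau$ tends to zero with $\tau$. For small $\tau$ this gives a contradiction. So the $L_p(f_i,T)$ with $i\in I$ are algebraically independent.

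\emph{The bound $2$.} Suppose that \eqref{poly} involves only $f_1$ and $f_2$, and has total degree at most $d$. The series $L_p(f_2,T)$ is non-zero, because $\mathcal A_2$ is non-empty. After dividing by a power of it, we may assume that some index has $n_2=0$. Let $(n,0)$ be such an index with $n$ maximal.

Apply (2) and (4) with $i=1$ and
\[
\Omega=\{x\in\R^k:1<x_1<2,\ x_2<-2d-1\}.
\]
With probability bounded below, we have
\[
1-o(1)\le Y_1\le2+o(1),\qquad Y_2\le-2d-1+o(1).
\]
Then $nY_1$ exceeds every other sum $n_1Y_1+n_2Y_2$ by at least $1-o(1)$. This is again a contradiction, so $L_p(f_1,T)$ and $L_p(f_2,T)$ are algebraically independent over $\C_p(T)$. \qed

\end{document}
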